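\documentclass[12pt]{article}

\usepackage{latexsym,amsmath,amssymb}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\abrd}{\operatorname{abrd}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}

\title{Period, index and cohomological dimension of henselian fields of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $K$ be a field of characteristic $0$, henselian for a valuation $v$
whose residue field $\kappa$ has characteristic $p>0$. The index of a
Galois cohomology class over $K$ is the greatest common divisor of the
degrees of the finite extensions which split it. At primes other than
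$p$, the index of a Brauer class is governed by $\kappa$ and the value
group (cf.\ [C1]). At the prime $p$, most of what is known concerns
complete discrete valuations. Suppose that $v$ is such a valuation and
$[\kappa:\kappa^p]=p^n$ with $n\geq 1$. Parimala and Suresh ([PS]) showed
that $\ind(\alpha)$ divides $\per(\alpha)^{2n}$ for $p$-primary
$\alpha\in\Br(K)$. Bhaskhar and Haase ([BH]) obtained the exponent $n+1$
for $n\leq 3$ and conjectured that the best exponent is always $n$ or
$n+1$. Chipchakov ([C2]) proved the lower bound. Recently Dutta ([D])
showed that, for odd $p$, every class in $H^q(K,\mu_p^{\otimes(q-1)})$ is
split by an extension of degree at most $p^{n+3-q}$, and that this is
optimal. For $p=2$ his result needs an assumption on the Brauer group of
$\kappa$.

This leaves open the prime $2$, and the valuations which are not
discrete. For the latter, the residue field and the value group do not
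see the extensions with defect. In this paper we treat every prime and
every valuation, of any rank. For the Brauer group we obtain the
following (cf.\ Corollary 4.4).

\paragraph*{Theorem.} Let $K$ be a henselian valued field of
characteristic $0$ and residue characteristic $p$, with $c=\cd_p(K)$
finite. Then $\ind(\alpha)$ divides $\per(\alpha)^c$ for every $p$-primary
$\alpha\in\Br(K)$.

\vskip 3mm

No such bound holds for general fields: Merkurjev ([Mer]) constructed
fields of cohomological dimension $2$ with classes of period $2$ and
arbitrarily large index.

The precise result is stated in terms of an invariant which replaces
$n+1$. For a rational number $0<\epsilon<1$, call $a_1,\dots,a_m\in
K^\times$ {\it $\epsilon$-independent} if
$$v\Big(\sum_I x_I^pa^I\Big)\leq \min_I v(x_I^pa^I)+\epsilon\, v(p)$$
for all $x_I\in K$, not all zero. Here $I$ runs over $\{0,\dots,p-1\}^m$
and $a^I=\prod a_i^{I_i}$. Let $\delta(K)$ be the supremum of the lengths
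of the $\frac12$-independent tuples. For a discrete valuation,
$\delta(K)=n+1$. Our main result is the following (cf.\ Theorem 3.5).

\paragraph*{Theorem.} Let $K$ be a henselian valued field of
characteristic $0$ and residue characteristic $p$, with
$\delta=\delta(K)$ finite. For $2\leq q\leq\delta+2$, the index of every
class in $H^q(K,\Z/p^r(j))$ divides $p^{r(\delta+2-q)}$.

\vskip 3mm

In particular the assumption for $p=2$ in [D] is not needed for the bound
on the index (cf.\ Corollary 3.6 and Proposition 3.7).

\paragraph*{Corollary.} Let $K$ be a henselian discretely valued field of
characteristic $0$ with residue field of characteristic $2$ and
$[\kappa:\kappa^2]=2^n$. For $2\leq q\leq n+2$, the index of every class
in $H^q(K,\Z/2)$ divides $2^{n+3-q}$. The bound is attained for all such
$n$ and $q$.

\vskip 3mm

Let $\abrd_p(K)$ be the least $b\leq\infty$ such that $\ind(\alpha)$
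divides $\per(\alpha)^b$ for all $p$-primary Brauer classes over all
finite extensions of $K$. The next result (cf.\ Theorems 4.3 and 4.6)
shows that $\delta$ is the right invariant. For discrete valuations the
first assertion is due to Kato ([K]). We do not determine which of the two
possible values occurs for a given field.

\paragraph*{Theorem.} For every henselian valued field $K$ of
characteristic $0$ and residue characteristic $p$ we have
$\delta(K)\leq\cd_p(K)\leq\delta(K)+1$, and $\abrd_p(K)$ is finite if and
only if $\cd_p(K)$ is finite. If the valuation has rank one, then
$\delta(K)-1\leq\abrd_p(K)\leq\delta(K)$.

\vskip 3mm

With Mehmeti's local-global principle ([Meh]) this gives a bound for
function fields (cf.\ Theorem 5.1).

\paragraph*{Theorem.} Let $k$ be a field of characteristic $0$, complete
for a rank one valuation of residue characteristic $p$, with $c=\cd_p(k)$
finite. Let $E$ be the function field of a curve over $k$. Then
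$\ind(\alpha)$ divides $\per(\alpha)^{c+1}$ for every $p$-primary
$\alpha\in\Br(E)$.

\vskip 3mm

As in [PS] and [D], we split classes by adjoining $p$th roots of lifts of
part of a $p$-basis. For $p=2$ an arbitrary choice of basis can leave an
unramified class behind. We therefore adapt the basis to the class. We
integrate the associated differential form down to a closed $2$-form, and
take eigenfunctions of derivations preserving that $2$-form. To pass to
arbitrary valuations we coarsen the valuation of an ultrapower. The use of
such coarsenings to remove defect is taken from the model theory of valued
fields ([AK], [JK]).

Throughout, $k_q(F)=K^M_q(F)/p$. If $F$ has characteristic $0$, then
$k_q(F)\simeq H^q(F,\mu_p^{\otimes q})$ by the theorem of Rost and
Voevodsky ([V]). All valued fields have characteristic $0$ and residue
characteristic $p$ unless stated otherwise. We write $1$ for the value of
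$p$, and use the same convention for its rational multiples.

\section*{1. Symbols over fields of characteristic $p$}

In this section $\kappa$ is a field of characteristic $p$ with
$[\kappa:\kappa^p]=p^n$, whose absolute Galois group is a pro-$p$ group.
Thus a nonconstant polynomial of degree less than $p$ over a field between
$\kappa^p$ and $\kappa$ has a root in that field. The map
$\dlog:k_q(\kappa)\to\Omega^q=\Omega^q_\kappa$ is injective ([BK],
Theorem 2.1). We call the forms in its image {\it logarithmic}.

Let $t_1,\dots,t_n$ be a $p$-basis. Put $\kappa_j=\kappa^p(t_1,\dots,t_j)$
and $\partial_j=t_j\,\partial/\partial t_j$. For $s=(s_1<\dots<s_q)$ put
$\omega_s=\dlog\{t_{s_1},\dots,t_{s_q}\}$, and write $s'\leq s$ if
$s'_i\leq s_i$ for all $i$. We have
$$\Omega^q=\bigoplus_{\nu\in\{0,\dots,p-1\}^n}\Omega^q(\nu),\qquad
\Omega^q(\nu)=\bigoplus_s\kappa^p\,t^\nu\omega_s .$$
We call the component with $\nu=0$ the {\it constant term}. On
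$\Omega^\bullet(\nu)$ the differential is multiplication by
$\ell_\nu=\sum\nu_i\dlog t_i$. Hence a form is exact if and only if it is
closed and has constant term zero. Put $\Phi(\sum a_s\omega_s)=\sum
a_s^p\omega_s$. This represents the inverse Cartier operator, so
$\Phi\omega-\omega$ is exact when $\omega$ is logarithmic. In particular
\begin{equation}\label{cartier}
\mbox{if $\textstyle\sum a_s\omega_s$ is logarithmic, the constant term of $a_s$ is $a_s^p$.}
\end{equation}

The next two lemmas are due to Kato ([K], \S1). We give the proofs since
we need them for an order other than the lexicographic one. Say that $\nu$
is {\it $s$-admissible} if $\nu\neq0$ and the largest $j$ with
$\nu_j\neq0$ occurs in $s$.

\paragraph*{Lemma 1.1.} (Kato) Let $a\in\kappa^\times$ be such that
$a^p-a$ is a $\kappa^p$-linear combination of monomials $t^\nu$ with $\nu$
$s$-admissible. Then there are $x_i\in\kappa_{s_i}^\times$ such that
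$$\dlog\{x_1,\dots,x_q\}-a\omega_s\in\sum_{s'<s}\kappa\,\omega_{s'}.$$

\paragraph*{Proof.} For $x_i\in\kappa_{s_i}^\times$ the form
$\dlog\{x_1,\dots,x_q\}$ involves only the $\omega_{s'}$ with $s'\leq s$,
and the coefficient of $\omega_s$ is $\prod_i\partial_{s_i}(x_i)/x_i$. We
write $a$ as such a product by induction on $q$.

Put $m=s_q$ and $\partial=\partial_m$. By hypothesis $a\in\kappa_m$. For
$b\in\kappa_m=\bigoplus_{i<p}\kappa_{m-1}t_m^i$ let $b_0$ be the component
in $\kappa_{m-1}$, so that $\partial^{p-1}b=b-b_0$. The constant term of
$a_0$ is $a^p$, hence $a_0\neq0$. Choose $a'\in\kappa_{m-1}$ with
$a'^{\,p-1}=a^p/a_0$, and put $b=a/a'$. Then $b^p=b_0$. By Jacobson's
formula, as operators on $\kappa_m$,
$$(\partial-b)^p=\partial^p-b^p-\partial^{p-1}(b)=\partial-b .$$
So $\partial-b$ has an eigenvector with eigenvalue in $\F_p$. Multiplying
it by a power of $t_m$ we get $x_q\in\kappa_m^\times$ with $\partial
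(x_q)/x_q=b$. Further
$$a'^{\,p}-a'=(a'/a)^p(a^p-a_0),$$
so $a'$ satisfies the hypothesis for $(s_1,\dots,s_{q-1})$. If $q>1$ we
conclude by induction. If $q=1$, then $a'\in\F_p^\times$ and we replace
$x_1$ by a power. \hfill $\Box$

\paragraph*{Lemma 1.2.} (Kato) Let $\Sigma$ be a set of increasing
$q$-tuples such that $s'\leq s\in\Sigma$ implies $s'\in\Sigma$, and let
$\Omega_\Sigma=\sum_{s\in\Sigma}\kappa\,\omega_s$. Let $\omega\in\Omega^q$
satisfy
$$\Phi\omega-\omega\in\Omega_\Sigma+d\Omega^{q-1}.$$
Then $\omega$ is congruent modulo $\Omega_\Sigma$ to a sum of forms
$\dlog\{x_1,\dots,x_q\}$ with $x_i\in\kappa_{s_i}^\times$, where each $s$
is less than or equal to a tuple occurring in $\omega$.

\paragraph*{Proof.} Refine $\leq$ to a total order $\preceq$ in which
$\Sigma$ is an initial segment. Let $a\omega_s$ be the largest nonzero
term of $\omega$. We may assume that $s\notin\Sigma$. Let $W$ be the span
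of the $\omega_{s'}$ with $s'\prec s$. Then $(a^p-a)\omega_s\in
W+d\Omega^{q-1}$, and this holds for each component $\nu$ separately.

Exact forms have constant term zero, so $a^p-a$ has constant term zero.
Let $\nu\neq0$, and suppose that the largest $m$ with $\nu_m\neq 0$ does
not occur in $s$. The substitution $\dlog t_m\mapsto\dlog
t_m-\nu_m^{-1}\ell_\nu$ defines an endomorphism of $\Omega^q(\nu)$. It
kills the exact forms, fixes $t^\nu\omega_s$ and preserves
$W\cap\Omega^q(\nu)$. Hence $t^\nu$ does not occur in $a^p-a$.

Thus (1.1) applies. After subtracting the logarithmic form it provides,
the hypothesis still holds and $\omega\in W$. We conclude by induction on
$s$. \hfill $\Box$

\paragraph*{Lemma 1.3.} Let $\kappa^p\subsetneq E\subset\kappa$ be a field
and $\theta\in\Omega^2_{E/\kappa^p}$ a closed form. Then there are a field
$\kappa^p\subset E'\subset E$ with $[E:E']=p$, an element $u\in E\setminus
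E'$ and forms $\eta\in\Omega^1_{E'/\kappa^p}$,
$\theta'\in\Omega^2_{E'/\kappa^p}$ such that
$$\theta=\dlog u\wedge\eta+\theta'\qquad\mbox{or}\qquad
\theta=du\wedge\eta+\theta' .$$

\paragraph*{Proof.} Let $\mathfrak g$ be the set of $\kappa^p$-derivations
$X$ of $E$ whose Lie derivative kills $\theta$. It is a finite dimensional
$\kappa^p$-vector space, stable under $X\mapsto X^p$. Since $\theta$ is
closed, $X\in\mathfrak g$ if and only if the contraction $\iota_X\theta$
is closed. If $\theta$ is degenerate, there is $X\neq0$ with
$\iota_X\theta=0$. If not, there is $X$ with $\iota_X\theta$ exact and
nonzero. So $\mathfrak g$ contains some $X\neq0$.

We claim that $\mathfrak g$ contains $Y\neq0$ with $Y^p=Y$ or $Y^p=0$. If
$X$ is nilpotent, take the last nonzero $X^{p^i}$. Otherwise let
$\mathfrak t\neq0$ be the $\kappa^p$-span of the $X^{p^i}$, $i\geq N$,
where $N$ is so large that this span no longer decreases. Its elements
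commute, so $Y\mapsto Y^p$ is a $p$-linear endomorphism of $\mathfrak t$,
and its image spans $\mathfrak t$. Over a separable closure of $\kappa^p$,
the fixed vectors of such an endomorphism form an $\F_p$-vector space of
dimension $\dim\mathfrak t$ ([Ka], Proposition 4.1.1). The Galois group is
pro-$p$, so it fixes a nonzero element $Y$ of this space. This proves the
claim.

Let $E'=\ker Y$. There is $u\in E^\times$ with $Y(u)=u$ in the first case
and $Y(u)=1$ in the second, and $E=E'(u)$ has degree $p$ over $E'$. The
Lie derivative along $Y$ kills $\Omega^1_{E'/\kappa^p}$. It also kills
$\dlog u$ in the first case and $du$ in the second. Write $\theta$ in the
basis built from this form and a basis of $\Omega^1_{E'/\kappa^p}$. Then
the coefficients are killed by $Y$, so they lie in $E'$. \hfill $\Box$

\paragraph*{Proposition 1.4.} Let $2\leq q\leq n$, $k=n+2-q$ and $\xi\in
k_q(\kappa)$. Then there are $p$-independent elements
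$u_1,\dots,u_k\in\kappa$ and $\beta_1,\dots,\beta_k\in k_{q-1}(\kappa)$
such that
$$\xi-\sum_{i=1}^k\{u_i\}\cdot\beta_i$$
is a sum of symbols each having three entries in
$\kappa^p(u_1,\dots,u_k)$. For $q=2$ this means that it is zero.

\paragraph*{Proof.} Fix a $p$-basis $t_1,\dots,t_n$. Put $E=\kappa_k$ and
$\sigma=\dlog\{t_{k+1},\dots,t_n\}$, a form of degree $q-2$. Let $J$ be
the ideal of $\Omega^\bullet$ generated by $dE$. A form $\psi$ of degree
$r+q-2$ can be written uniquely as
$$\psi\equiv\psi'\wedge\sigma\pmod{J^{r+1}},\qquad
\psi'\in\kappa\otimes_E\Omega^r_{E/\kappa^p}.$$
The monomials in $t_{k+1},\dots,t_n$ with exponents less than $p$ form a
basis of $\kappa$ over $E$. Let $\int\psi\in\Omega^r_{E/\kappa^p}$ be the
coefficient of the monomial $1$ in $\psi'$. Neither $J$ nor $\int$ changes
if we replace $t_1,\dots,t_k$ by another $p$-basis of $E$ over $\kappa^p$.
The description of $d$ on $\Omega^\bullet(\nu)$ shows that $\int$ commutes
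with $d$. Moreover
\begin{equation}\label{fibre}
\mbox{if $\psi\in\Omega^{q-1}$ and $\textstyle\int\psi=0$, then $\psi\in J^2+d\Omega^{q-2}$.}
\end{equation}
Indeed, modulo $J^2$ such a $\psi$ is a $\kappa^p$-linear combination of
forms $t^\nu\dlog t_i\wedge\sigma$ with $i\leq k$ and $\nu_l\neq0$ for
some $l>k$. Let $\sigma_l$ be $\sigma$ with the factor $\dlog t_l$
removed. Then such a form is congruent modulo $J^2$ to
$\pm\nu_l^{-1}d(t^\nu\dlog t_i\wedge\sigma_l)$.

We now construct, by descending induction on $j$, fields $E=E_k\supset
\dots\supset E_0=\kappa^p$, elements $u_j$ with $E_j=E_{j-1}(u_j)$ of
degree $p$ over $E_{j-1}$, and classes $\beta_j$, such that
$$\omega^{(j)}=\dlog\Big(\xi-\sum_{i>j}\{u_i\}\cdot\beta_i\Big)
\quad\mbox{satisfies}\quad \int\omega^{(j)}\in\Omega^2_{E_j/\kappa^p}.$$
Suppose this is achieved for some $j\geq1$. Put $\omega=\omega^{(j)}$ and
$\theta=\int\omega$. The form $\theta$ is closed. Apply (1.3) to $E_j$ and
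$\theta$ to get $E_{j-1}$, $u_j$, $\eta$ and $\theta'$. Change the
$p$-basis of $E$ so that $t_1,\dots,t_{j-1}$ generate $E_{j-1}$ and
$t_j=u_j$.

\textbf{Case 1:} $\theta=du_j\wedge\eta+\theta'$. For $i<j$, the
coefficient of $\dlog t_i\wedge\dlog t_j$ in $\theta$ lies in
$t_jE_{j-1}$, so its constant term is zero. This is also the constant term
of the coefficient of $\dlog t_i\wedge\dlog t_j\wedge\sigma$ in $\omega$.
By \eqref{cartier} the latter coefficient is zero, and hence so is the
former. Thus $\eta=0$ and we take $\beta_j=0$.

\textbf{Case 2:} $\theta=\dlog u_j\wedge\eta+\theta'$. Let
$\psi\in\Omega^{q-1}$ be the contraction of $\omega$ with $\partial_j$.
Then $\int\psi=\eta$. The coefficients of $\psi$ are, up to sign,
coefficients of $\omega$. So \eqref{cartier} shows that $\int\Phi\psi$ is
the constant term $\eta_0$ of $\eta$. Since $\theta$ is closed, so is
$\eta$. Therefore $\eta-\eta_0=df$ for some $f\in E_{j-1}$, and
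$$\int\big(\Phi\psi-\psi+d(f\sigma)\big)=0 .$$
By \eqref{fibre}, $\Phi\psi-\psi\in J^2+d\Omega^{q-2}$. Now
$J^2\cap\Omega^{q-1}=\Omega_\Sigma$, where $\Sigma$ is the set of tuples
with at least two entries $\leq k$. By (1.2) there is $\beta_j\in
k_{q-1}(\kappa)$ with $\dlog\beta_j\equiv\psi$ modulo $J^2$. Then
$$\int\big(\omega-\dlog u_j\wedge\dlog\beta_j\big)
=\theta-\dlog u_j\wedge\eta=\theta',$$
which completes the inductive step.

At the end we have $\int\omega^{(0)}=0$. By \eqref{cartier}, the
coefficient in $\omega^{(0)}$ of each $\dlog t_i\wedge\dlog
t_l\wedge\sigma$ with $i<l\leq k$ is zero. That is, $\omega^{(0)}\in J^3$.
If $q=2$ this says that $\omega^{(0)}=0$. If $q\geq3$, every $s$ occurring
in $\omega^{(0)}$ has $s_3\leq k$. By (1.2) with $\Sigma$ empty,
$\omega^{(0)}$ is a sum of forms $\dlog\{x_1,\dots,x_q\}$ with
$x_1,x_2,x_3\in E$. The proposition follows from the injectivity of
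$\dlog$. \hfill $\Box$

\section*{2. Symbols over valued fields}

Let $(F,w)$ be a valued field with valuation ring $\cO$, maximal ideal
$\fm$, value group $\Gamma$ and residue field $\kappa$. Put
$$d(w)=\dim_{\F_p}\Gamma/p\Gamma+\log_p[\kappa:\kappa^p],$$
an integer or $\infty$. A {\it basis} of $F$ is a family $(t_i)$
consisting of elements whose values form a basis of $\Gamma/p\Gamma$,
together with units whose residues form a $p$-basis of $\kappa$. For any
finite part of a basis we have
\begin{equation}\label{orth}
w\Big(\sum_Ix_I^pt^I\Big)=\min_Iw(x_I^pt^I).
\end{equation}
If $d(w)$ is finite, then for every $a\in F^\times$ there are $x_I\in F$
with $w(a-\sum x_I^pt^I)>w(a)$. In this section we ask for more.

\paragraph*{Assumption ($\ast$):} The number $d=d(w)$ is finite, and every
positive element of $\Gamma$ has a multiple $\geq1$. For every basis $t$
and every $a\in F^\times$ there are $x_I\in F$ with
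$$w\Big(a-\sum_Ix_I^pt^I\Big)\geq w(a)+1 .$$

By \eqref{orth}, each term then satisfies $w(x_I^pt^I)\geq w(a)$.

For $\gamma>0$ let $U^\gamma_q(F)\subset k_q(F)$ be generated by the
symbols having an entry $1+x$ with $w(x)\geq\gamma$. Let $U_q(F)$ be the
union of these subgroups. Suppose that $F$ contains a primitive $p$th root
of unity $\zeta$, and put $\lambda=\zeta-1$. Then $w(\lambda)=1/(p-1)$ and
\begin{equation}\label{kummer}
(1+\lambda z)^p=1+\lambda^p\big(z^p-z+\lambda h(z)\big),
\end{equation}
where $h\in\Z[\zeta][z]$ has degree less than $p$. If $F$ is also
henselian, it follows that $1+\lambda^p\fm\subset F^{\times p}$. Hence
$U_q^\gamma(F)=0$ for $\gamma>p/(p-1)$.

\paragraph*{Lemma 2.1.} (cf.\ [BK], Lemma 4.1) For nonzero $x,y\in\fm$ we
have $\{1+x,1+y\}\in U_2^{w(x)+w(y)}(F)$.

\paragraph*{Proof.} Put $z=xy/(1+x)$, so that $1+x(1+y)=(1+x)(1+z)$. Since
$\{1+x,-x\}=0$, we get
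$$0=\{1+x(1+y),-x(1+y)\}=\{1+x,1+y\}+\{1+z,-x(1+y)\}.$$
This proves the lemma. \hfill $\Box$

\vskip 3mm

For complete discrete valuations the next lemma follows from Kato's
description of the graded pieces ([K]). It is used in this way, for $q=2$,
in ([LPS], Corollary 1.2) and in [PS].

\paragraph*{Lemma 2.2.} Suppose that $F$ is henselian, contains $\zeta$
and satisfies ($\ast$). Let $t_1,\dots,t_d$ be a basis. Then $U_q(F)$ is
generated by the symbols $\{1+x,t_{i_1},\dots,t_{i_{q-1}}\}$ with
$x\in\fm$ and $i_1<\dots<i_{q-1}$.

\paragraph*{Proof.} Let $V$ be the subgroup generated by these symbols.
For $\gamma>0$ in $\Gamma$ put $\gamma'=\gamma+\min(\gamma,1)$. By
($\ast$), finitely many iterations of $\gamma\mapsto\gamma'$ lead beyond
$p/(p-1)$. So it is enough to show that $U_q^\gamma\subset
V+U_q^{\gamma'}$.

Let $x\neq 0$ with $w(x)\geq\gamma$, and let $f\in F^\times$. By ($\ast$)
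there is $g=\sum g_I$, with $g_I=x_I^pt^I$, such that $w(f/g-1)\geq1$ and
$w(g_I)\geq w(g)$. We omit the terms with $g_I=0$. Put $z=x/g$. Then
$1+zg$ and $\prod(1+zg_I)$ differ by an element of value $\geq2\gamma$.
Using (2.1) and the Steinberg relation we get, modulo $U_2^{\gamma'}$,
$$\{1+x,f\}\equiv\{1+zg,g\}=-\{1+zg,-z\}
\equiv-\sum_I\{1+zg_I,-z\}=\sum_I\{1+zg_I,t^I\}.$$
Apply this to each entry in turn. It shows that $U_q^\gamma$ is generated
modulo $U_q^{\gamma'}$ by symbols $\{1+x,t_{i_1},\dots,t_{i_{q-1}}\}$ with
$w(x)\geq\gamma$. If two indices coincide we use $\{t,t\}=\{-1,t\}$. The
symbol is then zero if $p$ is odd. If $p=2$ it lies in $U_q^{\gamma+1}$ by
(2.1), since $-1=1-2$. \hfill $\Box$

\paragraph*{Proposition 2.3.} Suppose that $F$ is henselian, satisfies
($\ast$) and has a pro-$p$ absolute Galois group. Let $2\leq q\leq d+2$
and $\alpha\in k_q(F)$. Then $\alpha$ is split by adjoining the $p$th
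roots of $d+2-q$ elements of $F$. In particular $k_q(F)=0$ for $q\geq
d+2$.

\paragraph*{Proof.} The field $F$ contains $\zeta$, and $\kappa$ satisfies
the hypotheses of \S1. Let $[\kappa:\kappa^p]=p^n$, and let
$\pi_1,\dots,\pi_\tau$ be elements whose values form a basis of
$\Gamma/p\Gamma$, so that $d=n+\tau$. The group $k_q(F)$ is generated by
symbols whose entries are units and distinct $\pi_i$. Lifting entries
gives a homomorphism $k_j(\kappa)\to k_j(F)/U_j(F)$, whose image contains
all symbols of units. In particular a symbol of more than $n$ units lies
in $U_j(F)$.

We shall choose a basis and a subset $T$ of it with $d+2-q$ elements, and
put $L=F(\sqrt[p]{t}:t\in T)$. Any $q-1$ distinct elements of the basis
include an element of $T$. So by (2.2) all of $U_q(F)$ dies in $L$.

\textbf{Case 1:} $n<q-2$. Take any basis containing the $\pi_i$, and let
$T$ consist of $d+2-q$ of the $\pi_i$. There remain $q-2-n$ of the
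$\pi_i$. So a generator of $k_q(F)$ with no entry in $T$ has at least
$n+2$ unit entries, and lies in $U_q(F)$. Hence $\alpha_L=0$.

\textbf{Case 2:} $n\geq q-2$. Put $k=n+2-q$. Modulo $U_q(F)$ and symbols
involving some $\pi_i$, the class $\alpha$ is the lift of some $\xi\in
k_q(\kappa)$. If $q>n$, then $\xi=0$ and we take any $p$-independent
$u_1,\dots,u_k\in\kappa$. Otherwise we take them from (1.4). Lift them to
units $\tilde u_i$, let $T=\{\pi_1,\dots,\pi_\tau,\tilde u_1,\dots,\tilde
u_k\}$, and complete $T$ to a basis.

By (1.4), $\alpha_L$ is a sum of symbols each having three entries which
are units of the form $f=\sum x_I^p\tilde u^I$ with $x_I\in\cO$. Choose
$z_i\in L$ with $z_i^p=\tilde u_i$. Then
$$f\equiv\Big(\sum x_Iz^I\Big)^p\pmod{p\cO_L},$$
so $f\in L^{\times p}(1+p\cO_L)$. Applying (2.1) twice, we get
$\alpha_L\in U_q^3(L)$. This group is zero because $3>p/(p-1)$.
\hfill $\Box$

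\section*{3. Period-index bounds}

Let $(K,v)$ be a valued field. Fix a nonprincipal ultrafilter on the
natural numbers and let $(K^\sharp,v^\sharp)$ be the ultrapower. It is an
$\aleph_1$-saturated elementary extension of $(K,v)$. Let $\Delta$ be the
convex subgroup of those values $\gamma$ with $N|\gamma|<1$ for all
positive integers $N$. Let $w$ be the coarsening of $v^\sharp$ obtained by
dividing the value group by $\Delta$. It has residue characteristic $p$,
and it is henselian if $v$ is. An $\epsilon$-independent tuple of $K$
remains $\epsilon$-independent for $v^\sharp$, and hence for $w$.

\paragraph*{Lemma 3.1.} If $d(w)$ is finite, then $(K^\sharp,w)$ satisfies
($\ast$).

\paragraph*{Proof.} The condition on the value group holds by
construction. Let $t$ be a basis. For each $a\neq0$ there are $N\geq1$ and
$x_I$ with
$$v^\sharp\Big(a-\sum x_I^pt^I\Big)\geq v^\sharp(a)+1/N .$$
For fixed $N$ this is a first order condition on $a$ with parameters $t$.
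By saturation one $N$ works for all $a$. Apply this to $a$ and then to the
successive remainders, $N$ times in all. We get $x_{I,l}$ with
$w(x_{I,l}^pt^I)\geq w(a)$ and
$$w\Big(a-\sum_I\sum_lx_{I,l}^pt^I\Big)\geq w(a)+1 .$$
Replacing $\sum_lx_{I,l}^p$ by $(\sum_lx_{I,l})^p$ changes the sum by an
element of value $\geq w(a)+1$. \hfill $\Box$

\paragraph*{Lemma 3.2.} Let $(E,w)$ be a valued field and $F$ a subfield.
Let $b_1,\dots,b_M\in E^\times$ and $g_1,\dots,g_N\in E$ with $M>N$.
Suppose that there are $c_{jl}\in F$ with
$$w(c_{jl}^pg_l)\geq w(b_j),\qquad
w\Big(b_j-\sum_lc_{jl}^pg_l\Big)\geq w(b_j)+1 .$$
Then there are $x_j\in F$, not all zero, with $w(\sum x_j^pb_j)\geq\min
w(x_j^pb_j)+1$.

\paragraph*{Proof.} Take a nonzero solution of the $N$ linear equations
$\sum_jx_jc_{jl}=0$. Modulo elements of value $\geq\min w(x_j^pb_j)+1$ we
have $\sum_jx_j^pb_j\equiv\sum_l(\sum_jx_jc_{jl})^pg_l=0$. \hfill $\Box$

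\paragraph*{Proposition 3.3.} We have $\delta(K)=d(w)$. If
$m\leq\delta(K)$, then $K$ contains an $\epsilon$-independent $m$-tuple
for every $\epsilon$.

\paragraph*{Proof.} Let $m\leq d(w)$. By \eqref{orth}, $m$ elements of a
basis of $(K^\sharp,w)$ are $\epsilon$-independent for $v^\sharp$. The
existence of such a tuple is a first order statement, so it holds in $K$.
Conversely, let $m>d(w)$ and $a_1,\dots,a_m\in K^\times$. By (3.1) we may
apply (3.2) to the $p^m$ monomials $a^J$ and the $p^{d(w)}$ monomials
$t^I$ in a basis. So the tuple is not $\frac12$-independent for $w$, and
hence not for $v$. \hfill $\Box$

\vskip 3mm

The ring $\cO_K[1/p]$ is a valuation ring. Let $\Gamma_1$ be its value
group and $K_1$ its residue field, which has characteristic $0$. The
valuation induced by $v$ on $K_1$ has a unique coarsening of rank one. Its
residue characteristic is $p$, and we regard $K_1$ as a valued field by
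means of it. It is henselian if $K$ is.

\paragraph*{Corollary 3.4.}
\begin{enumerate}
\item[(a)] $\delta(K)\geq d(v)$, with equality if $v$ is discrete.
\item[(b)] If $L/K$ is an algebraic extension of valued fields, then
$\delta(L)\leq\delta(K)$, with equality if $L/K$ is finite.
\item[(c)] $\delta(K)=\dim_{\F_p}\Gamma_1/p\Gamma_1+\delta(K_1)$.
\item[(d)] If $v$ has rank one, then $K$ and its completion have the same
$\delta$.
\end{enumerate}

\paragraph*{Proof.} The inequality in (a) follows from \eqref{orth}. If
$v$ is discrete, then $\Delta=0$ and $d(w)=d(v)$. For (b), both terms of
$d(w)$ are unchanged by a finite extension, and an independent tuple of
$L$ lies in a finite extension of $K$. For (c), $w$ is the composite of a
valuation with value group $\Gamma_1^\sharp$ and the valuation $w$ of
$K_1^\sharp$. For (d), an $\epsilon$-independent tuple of $K$ stays so in
the completion by continuity. Also, $\epsilon$-independence is unaffected
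by multiplying the $a_i$ by elements congruent to $1$ modulo $p$.
\hfill $\Box$

\paragraph*{Theorem 3.5.} Let $K$ be a henselian valued field with
$\delta=\delta(K)$ finite, and let $2\leq q\leq\delta+2$. Then the index
of every $\alpha\in H^q(K,\Z/p^r(j))$ divides $p^{r(\delta+2-q)}$. In
particular
$$\abrd_p(K)\leq\delta\qquad\mbox{and}\qquad\cd_p(K)\leq\delta+1 .$$

\paragraph*{Proof.} For a prime $l\neq p$, the class $\alpha$ vanishes on
a Sylow pro-$l$ subgroup of the absolute Galois group. So $\ind(\alpha)$
is a power of $p$. It is therefore enough to find a splitting field whose
degree has $p$-adic valuation at most $r(\delta+2-q)$. By (3.4(b)) and the
exact sequence
$$0\to\Z/p^{r-1}(j)\to\Z/p^r(j)\to\Z/p(j)\to0,$$
we may assume that $r=1$.

Let $K'$ be the fixed field of a Sylow pro-$p$ subgroup. A splitting field
of degree $p^e$ over $K'$ descends to one of degree $p^e$ over a finite
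extension of $K$ of degree prime to $p$. Over $K'$ we may regard $\alpha$
as an element of $k_q(K')$. Put $F=K'^{\,\sharp}$. Every irreducible
polynomial over $F$ has $p$-power degree, so the absolute Galois group of
$F$ is pro-$p$. By (3.3) and (3.4(b)) we have
$d(w)=\delta(K')\leq\delta$. By (3.1) and (2.3), $\alpha$ vanishes in
$k_q(F[X]/(f))$ for an irreducible polynomial $f$ of degree dividing
$p^{\delta+2-q}$.

This vanishing follows from finitely many of the defining relations of
$k_q$, involving finitely many elements of $F[X]/(f)$. The existence of an
irreducible polynomial of this degree, together with elements satisfying
this fixed list of relations, is a first order statement with parameters
in $K'$. So it holds in $K'$. This proves the first assertion.

The bound on $\abrd_p(K)$ is the case $q=2$, $j=1$, applied to the finite
extensions of $K$. The case $q=\delta+2$, applied to the same fields,
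gives $H^{\delta+2}(K',\Z/p)=0$. Hence $\cd_p(K)\leq\delta+1$.
\hfill $\Box$

\paragraph*{Corollary 3.6.} Let $K$ be a henselian discretely valued field
with $[\kappa:\kappa^p]=p^n$. For $2\leq q\leq n+2$, the index of every
class in $H^q(K,\Z/p(j))$ divides $p^{n+3-q}$.

\paragraph*{Proof.} We have $\delta(K)=n+1$ by (3.4(a)). \hfill $\Box$

\vskip 3mm

For odd $p$ and complete $K$, both (3.6) and the next proposition are in
[D].

\paragraph*{Proposition 3.7.} The bound in (3.6) is attained for all $p$,
$n$ and $q$.

\paragraph*{Proof.} Let $k$ be a perfect field of characteristic $p$ with
$H^1(k)=H^1(k,\Z/p)$ infinite. Let $K$ be a complete discretely valued
field containing $\zeta$, with residue field $k((x_1))\cdots((x_n))$. Put
$d=n+1$. We use the composite henselian valuation on $K$, with value group
$\Gamma=\Z^d$ and residue field $k$.

Let $L/K$ be finite, with value group $\Gamma_L$ and residue field $k_L$.
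A unit of $L$ is the product of a $p$th power and a principal unit. So it
is a norm from every unramified extension of degree $p$. Hence cup product
defines a map
$$H^1(k_L)\otimes\textstyle\bigwedge^{q-1}(\Gamma_L/p\Gamma_L)\longrightarrow H^q(L,\Z/p),$$
compatible with extension of $L$. This map is injective. Indeed, let $M$
be a complete discretely valued field of any characteristic, with
parameter $\pi$ and residue field $\overline M$ of characteristic $p$.
Then $(a,b)\mapsto a+b\cdot\{\pi\}$ is an injection $H^i_p(\overline
M)\oplus H^{i-1}_p(\overline M)\to H^i_p(M)$ of Kato's groups ([K],
Theorem 3). We apply this $d$ times.

Let the values of $t_1,\dots,t_d\in K$ form a basis of $\Gamma$. Choose
linearly independent $\chi_s\in H^1(k)$, indexed by the tuples $1\leq
s_1<\dots<s_{q-1}\leq d$, and put
$$\alpha=\sum_s\chi_s\cdot\{t_{s_1},\dots,t_{s_{q-1}}\}.$$
Suppose that $L$ splits $\alpha$. Let $m$ be the rank of
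$\Gamma/p\Gamma\to\Gamma_L/p\Gamma_L$. Then $p^{d-m}$ divides
$[\Gamma_L:\Gamma]$. By the injectivity above, the kernel of $H^1(k)\to
H^1(k_L)$ has dimension at least $\binom m{q-1}$. Since
$[L:K]=[\Gamma_L:\Gamma][k_L:k]$, the $p$-adic valuation of $[L:K]$ is at
least
$$d-m+\binom m{q-1}\geq d+2-q=n+3-q,$$
as required. \hfill $\Box$

\section*{4. Cohomological dimension and lower bounds}

\paragraph*{Lemma 4.1.} Let $k$ be complete for a valuation of rank one,
and extend this to a rank one valuation of the rational function field
$k(T)$. Then $\delta(k(T))\leq\delta(k)+1$.

\paragraph*{Proof.} We count coefficients as in the theorem of Tsen and
Lang. We may assume that $\delta=\delta(k)$ is finite. Let $m=\delta+2$
and suppose that $a_1,\dots,a_m\in k(T)$ are $\frac12$-independent.
Multiplying by $p$th powers, we may assume that they are polynomials. Let
$c$ bound the degrees of the monomials $a^J$, and choose $D$ with
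$Dp^m>(pD+c)p^\delta$.

Let $V_N$ be the space of polynomials of degree less than $N$. Since $k$
is complete, for every $\epsilon>0$ it has a $k$-basis $(e_j)$ such that
$v(\sum y_je_j)\leq\min v(y_je_j)+\epsilon$ for all $y_j\in k$ ([BGR],
\S2.6). By saturation, $V_N^\sharp\subset k(T)^\sharp$ has a
$k^\sharp$-basis which is orthogonal for $w$. Let $(e_j)$ and $(f_l)$ be
such bases for $N=D$ and $N=pD+c$. Let $t$ be a basis of $(k^\sharp,w)$ in
the sense of \S2.

Expand each $e_j^pa^J$ in the $f_l$ and apply (3.1) to the coefficients.
This shows that (3.2) applies, with $F=k^\sharp$, to the $Dp^m$ elements
$e_j^pa^J$ and the $(pD+c)p^\delta$ elements $t^If_l$. Let $x_{jJ}\in
k^\sharp$ be the resulting coefficients and put $x_J=\sum_jx_{jJ}e_j$. By
orthogonality,
$$\mu:=\min_{j,J}w(x_{jJ}^pe_j^pa^J)=\min_Jw(x_J^pa^J),$$
and $\sum x_J^pa^J\equiv\sum x_{jJ}^pe_j^pa^J\equiv0$ modulo elements of
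value $\geq\mu+1$. This contradicts the independence of the $a_i$.
\hfill $\Box$

\vskip 3mm

If $v$ has rank one and is not discrete, its value group is dense in
$\mathbf R$. The value group of $w$ is then $\mathbf R^\sharp/\Delta$,
which is divisible, and a basis of $(K^\sharp,w)$ consists of units.

\paragraph*{Proposition 4.2.} Let $K$ be a valued field of rank one. Let
$m\geq1$ and $\epsilon=(2p)^{-m}$. If $a_1,\dots,a_m$ are
$\epsilon$-independent, then $\{a_1,\dots,a_m\}\neq0$ in $k_m(K)$.

\paragraph*{Proof.} If the symbol vanishes, it vanishes over a finitely
generated subfield. So we may assume that $K$ is finitely generated. Give
$K(T)$ the Gauss valuation in which $T$ has irrational value. The $a_i$
remain $\epsilon$-independent. Indeed, for polynomials
$x_I=\sum_jx_{Ij}T^j$ we have
$$\sum_Ix_I^pa^I\equiv\sum_jT^{pj}\sum_Ix_{Ij}^pa^I$$
modulo elements of value $\geq\min v(x_I^pa^I)+1$. So we may also assume
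that $v$ is not discrete. The completion of $K$ is obtained from $\Q_p$ by
finitely many steps, each of which adjoins one element and completes. By
(3.4) and (4.1), $d=\delta(K)$ is finite.

It is enough to show that the symbol is nonzero in $F=K^\sharp$. The field
$(F,w)$ satisfies ($\ast$) and has a divisible value group. Multiplying by
$p$th powers, we may assume that the $a_i$ are units. Let $R=\cO/p\cO$ and
let $S\subset R$ be the subring of $p$th powers. By ($\ast$) and
\eqref{orth}, for every basis $t_1,\dots,t_d$ of $F$ the monomials $t^I$
form a basis of the $S$-module $R$. Hence $\Omega^1_{R/S}$ is free on the
$dt_i$.

Every element of $F^\times$ has the form $x^pu$ with $u$ a unit, and
$x^pu\mapsto du/u$ is a well defined homomorphism
$\dlog:F^\times\to\Omega^1_{R/S}$. We have $\dlog a\wedge\dlog(1-a)=0$.
This is clear if $a\in\cO$ and $1-a$ is a unit, and the other cases follow
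on replacing $a$ by $1-a$ or $1/a$. So we get a homomorphism
$k_m(F)\to\Omega^m_{R/S}$, and it is enough to show that
$da_1\wedge\dots\wedge da_m\neq0$.

Put $A_j=S[a_1,\dots,a_j]$ and, for a given basis,
$B_j=S[t_1,\dots,t_j]$; these are subrings of $R$. We construct
inductively a basis and elements $c_j,s_j\in\cO$ which are $p$th powers,
starting with $s_0=1$, such that
$$a_j-c_jt_j\in B_{j-1},\qquad s_jB_j\subset A_j,$$
$$w(c_j)\leq(2p)^{j-1}\epsilon,\qquad w(s_j)+\epsilon\leq(2p)^j\epsilon .$$
Suppose this is done up to $j-1$. Expand $a_j$ modulo $p$ in the basis.
Write the result as $P+Q$, where $P$ collects the monomials in
$t_1,\dots,t_{j-1}$. Then $s_{j-1}P\in A_{j-1}$. So there are
$y_I\in\cO$, with $a^I$ running over the monomials in $a_1,\dots,a_{j-1}$,
such that
$$w\Big(s_{j-1}a_j+\sum y_I^pa^I\Big)\geq\min(w(Q),1).$$
By $\epsilon$-independence the left hand side is at most
$w(s_{j-1})+\epsilon$, which is less than $1$. Hence $w(Q)\leq
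w(s_{j-1})+\epsilon$. Write $Q=c_jb$ with $c_j$ a $p$th power and $b$ a
unit. The residue of $b$ is not in $\kappa^p(\bar t_1,\dots,\bar
t_{j-1})$, so we may change the basis, keeping $t_1,\dots,t_{j-1}$, so that
$t_j=b$. Now $s_{j-1}c_jt_j\in A_j$, and
$s_j=s_{j-1}(s_{j-1}c_j)^{p-1}$ has the required properties.

Finally $da_1\wedge\dots\wedge da_m=c_1\cdots c_m\,dt_1\wedge\dots\wedge
dt_m$. This is nonzero since $w(c_1\cdots c_m)<(2p)^m\epsilon=1$.
\hfill $\Box$

\paragraph*{Theorem 4.3.} Let $K$ be a henselian valued field. Then
$\delta(K)\leq\cd_p(K)\leq\delta(K)+1$.

\paragraph*{Proof.} The upper bound is in (3.5). By (3.3) and (4.2) we
have $k_m(K_1)\neq0$ for all integers $m\leq\delta(K_1)$. Hence
$\cd_p(K_1)\geq\delta(K_1)$. Put $\tau=\dim_{\F_p}\Gamma_1/p\Gamma_1$. As
$K_1$ has characteristic $0$, the absolute Galois group of $K$ is a split
extension of that of $K_1$ by an abelian group with $p$-part $\Z_p^\tau$.
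So $\cd_p(K)=\tau+\cd_p(K_1)$, and we conclude by (3.4(c)). \hfill $\Box$

\paragraph*{Corollary 4.4.} Let $K$ be a henselian valued field with
$c=\cd_p(K)$ finite. For $2\leq q\leq c$, the index of every class in
$H^q(K,\Z/p^r(j))$ divides $p^{r(c+2-q)}$. Further $\abrd_p(K)\leq c$.

\paragraph*{Proof.} Combine (3.5) and (4.3). \hfill $\Box$

\vskip 3mm

It remains to construct division algebras of large index. We follow the
method used by Chipchakov ([C2]) for discrete valuations. Since our value
groups are divisible, we use inseparable residue extensions in place of
totally ramified extensions.

\paragraph*{Lemma 4.5.} Let $(F,w)$ be a henselian valued field containing
$\zeta$, with residue field $\kappa$. Let $t$ be a unit with $\bar
t\notin\kappa^p$, and let $b_1,\dots,b_m\in F$ satisfy
$$-p^{-m-1}\leq w(b_m)<\dots<w(b_1)<0 .$$
Put $a_i=1+\lambda^pb_i^{p^m}t$. Then
$M=F(\sqrt[p]{a_1},\dots,\sqrt[p]{a_m})$ has degree $p^m$ over $F$ and
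residue field $\kappa(\bar t^{\,1/p^m})$.

\paragraph*{Proof.} For $x$ in a finite extension of $F$ with
$w(x)\geq-1/p$, let $[x]$ be the class of $1+\lambda^px$ modulo $p$th
powers, written additively. We have $[x]=0$ if $w(x)>0$. Since
$2/p<w(\lambda^p)$, it follows that $[x+y]=[x]+[y]$. By \eqref{kummer},
$[x^p]=[x]$ if $w(x^p)\geq-1/p$.

We argue by induction on $m$, the case $m=0$ being trivial. Put
$g_i=b_i^{p^{m-1}}$. By \eqref{kummer}, $F'=F(\sqrt[p]{a_1})$ is generated
by an element $z$ with
$$z^p-z+\lambda h(z)=g_1^pt .$$
Then $w(z)=w(g_1)$, and $y=z/g_1$ is a unit with $\bar y^p=\bar t$. So the
residue field of $F'$ is $\kappa(\bar y)$, and $\bar y$ is not a $p$th
power in it. For $i\geq2$,
$$g_i^pt=(g_iy)^p-g_i^pg_1^{1-p}y+(g_i/g_1)^p\lambda h(z),$$
and the last term has value at least $1/(p-1)-1/p>0$. Put
$b_i'=b_i-b_i^pb_1^{1-p}$. Then over $F'$ we have
$$[g_i^pt]=[(g_i-g_i^pg_1^{1-p})y]=[(b_i')^{p^{m-1}}y],$$
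since the last two arguments differ by an element of value at least
$1-1/p$. As $w(b_i')=p\,w(b_i)-(p-1)w(b_1)$, the induction hypothesis
applies to $F'$, $y$ and $b_2',\dots,b_m'$. \hfill $\Box$

\paragraph*{Theorem 4.6.} Let $K$ be a henselian valued field. If the
valuation has rank one, then $\delta(K)-1\leq\abrd_p(K)\leq\delta(K)$. In
general, if one of $\abrd_p(K)$, $\cd_p(K)$ and $\delta(K)$ is finite,
then so are the other two.

\paragraph*{Proof.} Suppose that the rank is one, and let
$m+1\leq\delta(K)$. If $v$ is not discrete, put $K'=K(\zeta)$. If it is,
let $K'$ be obtained from $K(\zeta)$ by adjoining a compatible system of
$l$-power roots of a parameter, for a prime $l\neq p$. Then $K'$ is not
discretely valued, and $\delta(K')=\delta(K)$ by (3.4(a),(b)).

Let $F=K'^{\,\sharp}$. The value group of $w$ is divisible. So by (3.3)
there are units $t,t_1,\dots,t_m$ with $p$-independent residues, and there
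are elements $b_i$ as in (4.5). With $a_i$ and $M$ as in (4.5), consider
the product of symbol algebras of degree $p$
$$D=(a_1,t_1)\otimes\dots\otimes(a_m,t_m)=\bigoplus_IM\,y^I .$$
Here the $y_i$ commute with each other, $y_i^p=t_i$, and $y_i$ acts on $M$
by an $F$-automorphism. These automorphisms are trivial on the residue
field $\kappa_M=\kappa(\bar t^{\,1/p^m})$, which is purely inseparable
over the residue field $\kappa$ of $F$. So the ring
$\Lambda=\bigoplus\cO_My^I$ satisfies
$$\Lambda/\fm_M\Lambda=\kappa_M[Y_1,\dots,Y_m]/(Y_i^p-\bar t_i).$$
This is a field, since the $\bar t_i$ remain $p$-independent in
$\kappa_M$. The fields $M$ and $F$ have the same value group, so every
nonzero element of $D$ has an $F$-multiple in
$\Lambda\setminus\fm_M\Lambda$. Hence $D$ has no zero divisors.

The existence of $m$ symbol algebras of degree $p$ whose product is a
division algebra is a first order statement. So it holds over $K'$, and
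hence over a finite extension of $K$. Thus $\abrd_p(K)\geq m$. With (3.5)
this proves the first assertion.

For the second, by (3.5) and (4.3) it is enough to show that
$\delta(K)=\infty$ implies $\abrd_p(K)=\infty$. We use (3.4(c)). Suppose
that $\Gamma_1/p\Gamma_1$ is infinite. Take $\pi_1,\dots,\pi_{2m}\in K$
with values independent in this group. Then
$\bigotimes(\pi_{2i-1},\pi_{2i})$ is a totally ramified division algebra
over $K(\zeta)$, of period $p$ and index $p^m$. Otherwise
$\delta(K_1)=\infty$, and $\abrd_p(K_1)=\infty$ by the first assertion.
Since $\cO_K[1/p]$ is henselian, a division algebra over a finite
extension of $K_1$ lifts to one with the same period and index over the
corresponding unramified extension of $K$. \hfill $\Box$

\section*{5. Function fields of curves}

We recall the following theorem of Mehmeti ([Meh], Corollary 3.18). Let
$k$ be a field of characteristic $0$, complete for a rank one valuation,
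and let $E$ be the function field of a curve over $k$. Let $X$ be an
$E$-variety with an action of a connected rational linear algebraic group
$G$, such that $G(E')$ is transitive on $X(E')$ for every field extension
$E'/E$. Suppose that $X(E_v)\neq\emptyset$ for every rank one valuation
$v$ of $E$ which either extends the valuation of $k$ or is trivial on $k$.
Then $X(E)\neq\emptyset$. Here $E_v$ is the completion. We apply this to
generalized Severi-Brauer varieties, as in [HHK].

\paragraph*{Theorem 5.1.} Let $k$ be complete for a rank one valuation,
and let $E$ be the function field of a curve over $k$. Then
$$\abrd_p(E)\leq\delta(k)+1\leq\cd_p(k)+1 .$$

\paragraph*{Proof.} We may assume that $\delta=\delta(k)$ is finite.
Finite extensions of $E$ are again function fields of curves over $k$. So
by induction on the period it is enough to show that a class $\alpha\in
\Br(E)$ of period $p$ has index dividing $p^{\delta+1}$.

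If $v$ extends the valuation of $k$, then $\delta(E_v)\leq\delta+1$ by
(4.1) and (3.4(b),(d)). If $v$ is trivial on $k$, then $E_v\simeq k'((x))$
with $k'/k$ finite. This field is henselian for the composite of $v$ with
the valuation of $k'$, and for that valuation $\delta(E_v)=\delta+1$ by
(3.4(b),(c)). In both cases $\ind(\alpha_{E_v})$ divides $p^{\delta+1}$,
by (3.5).

Represent $\alpha$ by an algebra $A$ of degree greater than
$p^{\delta+1}$. Let $X$ be the variety of right ideals of $A$ of reduced
dimension $p^{\delta+1}$. For an extension $E'/E$, the set $X(E')$ is
nonempty if and only if $\ind(\alpha_{E'})$ divides $p^{\delta+1}$, and
$\mathrm{GL}_1(A)(E')$ acts transitively on it. The group
$\mathrm{GL}_1(A)$ is connected and rational. By Mehmeti's theorem
$X(E)\neq\emptyset$. The last inequality is (4.3). \hfill $\Box$

\section*{References}

\begin{enumerate}

\item[{[AK]}] S. Anscombe and F.-V. Kuhlmann, \emph{Notes on extremal and
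tame valued fields}, J. Symb. Log. {\bf 81} (2016), 400--416.

\item[{[BH]}] N. Bhaskhar and B. Haase, \emph{Brauer $p$-dimension of
complete discretely valued fields}, Trans. Amer. Math. Soc. {\bf 373}
(2020), 3709--3732.

\item[{[BK]}] S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology},
Publ. Math. IH\'ES {\bf 63} (1986), 107--152.

\item[{[BGR]}] S. Bosch, U. G\"untzer and R. Remmert,
\emph{Non-Archimedean analysis}, Grundlehren Math. Wiss. {\bf 261},
Springer, Berlin, 1984.

\item[{[C1]}] I. D. Chipchakov, \emph{On Brauer $p$-dimensions and
absolute Brauer $p$-dimensions of Henselian fields}, J. Pure Appl. Algebra
{\bf 223} (2019), 10--29.

\item[{[C2]}] I. D. Chipchakov, \emph{On the Brauer $p$-dimension of
Henselian discrete valued fields of residual characteristic $p>0$}, J.
Pure Appl. Algebra {\bf 226} (2022), 106948.

\item[{[D]}] S. Dutta, \emph{Period-index bounds for higher cohomology
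groups over complete discretely valued fields}, arXiv:2612.22305.

\item[{[HHK]}] D. Harbater, J. Hartmann and D. Krashen, \emph{Applications
of patching to quadratic forms and central simple algebras}, Invent. Math.
{\bf 178} (2009), 231--263.

\item[{[JK]}] F. Jahnke and K. Kartas, \emph{Beyond the
Fontaine-Wintenberger theorem}, J. Amer. Math. Soc. {\bf 38} (2025).

\item[{[K]}] K. Kato, \emph{Galois cohomology of complete discrete
valuation fields}, Algebraic $K$-theory, Part II, Lecture Notes in Math.
{\bf 967}, Springer, 1982, 215--238.

\item[{[Ka]}] N. M. Katz, \emph{$p$-adic properties of modular schemes and
modular forms}, Modular functions of one variable III, Lecture Notes in
Math. {\bf 350}, Springer, 1973, 69--190.

\item[{[LPS]}] M. Lieblich, R. Parimala and V. Suresh,
\emph{Colliot-Th\'el\`ene's conjecture and finiteness of $u$-invariants},
Math. Ann. {\bf 360} (2014), 1--22. (We use the numbering of the 2012
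preprint.)

\item[{[Meh]}] V. Mehmeti, \emph{Patching over Berkovich curves and
quadratic forms}, Compos. Math. {\bf 155} (2019), 2399--2438.

\item[{[Mer]}] A. S. Merkurjev, \emph{Simple algebras and quadratic
forms}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 55} (1991), 218--224.

\item[{[PS]}] R. Parimala and V. Suresh, \emph{Period-index and
$u$-invariant questions for function fields over complete discretely
valued fields}, Invent. Math. {\bf 197} (2014), 215--235.

\item[{[V]}] V. Voevodsky, \emph{On motivic cohomology with
$\Z/l$-coefficients}, Ann. of Math. {\bf 174} (2011), 401--438.

\end{enumerate}

\end{document}
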